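\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Que}[equation]{Question}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\cF}{\mathcal F}
\newcommand{\tM}{\widetilde M}
\newcommand{\bt}{\mathbf t}
\newcommand{\bn}{\mathbf n}
\newcommand{\bb}{\mathbf b}

\title{A smooth Nash--Kuiper theorem for open surfaces in $\RR^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every map from a noncompact Riemannian surface to $\RR^4$ with
Lipschitz constant less than one is a uniform limit of $C^\infty$ isometric
immersions. The surface may have any topology, and the dimension four is
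optimal. We also obtain a proper smooth isometric immersion of the hyperbolic
plane into $\RR^4$ with bounded second fundamental form.

As in \cite{CMM}, the position of the surface is fixed first, and its intrinsic
size is supplied afterwards by a perturbation that is small in $C^0$.
\end{abstract}

\maketitle

\section{Introduction}

In 1954 John Nash \cite{N} showed that a strictly short\footnote{A map is
strictly short if it decreases the length of every nonzero tangent vector.}
immersion of a Riemannian surface into $\RR^4$ can be uniformly approximated by
isometric immersions of class $C^1$. Kuiper \cite{K} did the same in $\RR^3$.
For smooth maps this fails in $\RR^3$, where by Hilbert's theorem \cite{H} the
hyperbolic plane $\HH^2$ has no smooth isometric immersion at all. In high
codimension it is true again: Gromov \cite{G1} proved the smooth approximation
theorem for $n$-manifolds in dimension $(n+2)(n+3)/2$. How far the dimension
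can be lowered is a recurring question in \cite{G1,G2}.

We consider this question for surfaces in $\RR^4$, the first dimension in which
the equations are underdetermined. Our main result, Theorem~\ref{t:main}, is
that \emph{on any noncompact Riemannian surface, every map to $\RR^4$ with
Lipschitz constant less than one can be uniformly approximated by $C^\infty$
isometric immersions.} Nothing is assumed about curvature, completeness,
orientability or topological type. In particular, every complete noncompact
surface has a proper smooth isometric immersion into $\RR^4$.

The closest earlier smooth results concern existence. Poznyak \cite{P} immersed
compact parts of complete Riemannian planes in $\RR^4$, and Gromov \cite{G1}
immersed compact surfaces in $\RR^5$. The recent preprint \cite{O} immerses
every closed surface in $\RR^4$. Refinements of Nash's iteration do approximate
short maps in low codimension, but by maps of class $C^{1,\alpha}$; see
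\cite{LL} and the references there.

Our construction is uniform, and so it also controls extrinsic curvature.
Blanu\v sa \cite{Bl} embedded $\HH^2$ in $\RR^6$, Rozendorn \cite{R} immersed it
in $\RR^5$, and Aminov \cite{A} bounded the normal curvatures of Rozendorn's
surface. By Bolotov \cite{Bo}, such a bound is impossible when the normal bundle
is flat. Theorem~\ref{t:hyp} gives \emph{a proper smooth isometric immersion of
$\HH^2$ into $\RR^4$ with bounded second fundamental form.}

The plan of the proof resembles that of Colding--Mart\'in--Minicozzi \cite{CMM}.
They produce area from maps that stay bounded while their derivatives are large,
and they keep two tasks apart. One step places the surface in space, and a
second, $C^0$-small step inserts area without disturbing the first. Here the
second step has to insert a prescribed metric exactly. We do this with a fine
periodic pattern of loops, in the spirit of Nash and Poznyak. The main new point
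is that the pattern can have dislocations, which allow it to follow an arbitrary
surface.

\section{Flat surfaces in $\RR^4$ near a short linear map}\label{s:flat}

This section describes the flat surfaces from which the pattern is made. Fix
$s\in[0,1)$. Let $E_1,\dots,E_4$ be the standard basis of $\RR^4$, put
$I(x,y)=xE_1+yE_3$, and let $J$ be the isometry that exchanges $(E_1,E_2)$ with
$(E_3,E_4)$.

\subsection{Example from plane curves}

Choose a smooth odd function $\beta$ with
\[
 \beta'>0,\qquad \beta(x+1)=\beta(x)+2\pi,\qquad \int_0^1\cos\beta=s .
\]
This is possible because the integral is $0$ for $\beta=2\pi x$ and is close to
$1$ when $\beta$ stays near $2\pi\ZZ$ most of the time. The unit speed curve
\[
 c(x)=(c_1(x),c_2(x))=\int_0^x(\cos\beta,\sin\beta)
\]
has positive curvature. The function $c_1$ is odd with $c_1(x+1)=c_1(x)+s$, and
$c_2$ is even and $1$-periodic. Thus $(c(x),c(y))$ is an isometric immersion of
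$\RR^2$ that differs from $sI$ by a periodic map.

\subsection{Examples from ribbons}

We now replace the first factor by a paper ribbon in the space $\RR^3$ with
oriented basis $E_1,E_2,E_4$. The ribbon is the classical rectifying developable
of a curve. For flat surfaces obtained by such compositions, see \cite{dCD}.

Let $\gamma(r)$, $r\in\RR$, be a unit speed curve in this $\RR^3$ with curvature
$\kappa>0$, torsion $\tau$ and Frenet frame $\bt,\bn,\bb$. Put $m=\tau/\kappa$.
Call $\gamma$ \emph{admissible} if $m$ is bounded and $|m'|\max|c_2|<1$. Then
\[
 x=r+c_2(y)\,m(r)
\]
defines a diffeomorphism $(r,y)\mapsto(x,y)$ of $\RR^2$, and we set
\[
 \Phi[\gamma](x,y)=\gamma(r)+c_2(y)\,(\bb+m\bt)(r)+c_1(y)E_3 .
\]
For the plane curve $c$ this gives $\Phi[c](x,y)=(c(x),c(y))$.

\begin{Lem}\label{l:ribbon}
The map $\Phi=\Phi[\gamma]$ induces the metric $dx^2+dy^2$. Its second
fundamental form is
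\begin{equation}\label{e:II}
 \kappa\,(1+c_2m')\,\bn\,dr^2+(c_2''\,\bb+c_1''E_3)\,dy^2 ,
\end{equation}
and the two coefficient vectors are nonzero and orthogonal. In the coordinates
$(r,y)$ we have $\Phi_r=(1+c_2m')\,\bt$.
\end{Lem}

\begin{proof}
The Frenet equations give $(\bb+m\bt)'=m'\bt$. This yields the formula for
$\Phi_r$ and
\[
 d\Phi=\bt\,dx+(c_2'\,\bb+c_1'E_3)\,dy .
\]
The two vectors here are orthonormal. To get \eqref{e:II}, differentiate again
and use $\kappa\,dx-\tau c_2'\,dy=\kappa(1+c_2m')\,dr$.
\end{proof}

If $\gamma(r+1)=\gamma(r)+sE_1$, then $\Phi[\gamma]-sI$ is $\ZZ^2$-periodic.
The next lemma is a form of the belt trick. It inserts or removes two periods by
a deformation through flat surfaces.

\begin{Lem}[Inserting two periods]\label{l:belt}
Let $\gamma$ be admissible with $\gamma(r+1)=\gamma(r)+sE_1$, and put
$U=\Phi[\gamma]-sI$. For either sign there is a smooth family of admissible
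curves $\gamma^\lambda$, $\lambda\in[0,1]$, with $\gamma^0=\gamma^1=\gamma$,
such that $U^\lambda=\Phi[\gamma^\lambda]-sI$ satisfies
\begin{equation}\label{e:belt}
 U^\lambda(x,y)=
 \begin{cases}
 U(x,y), & x\le -C,\\
 U(x+a(\lambda),y)+w(\lambda), & x\ge C .
 \end{cases}
\end{equation}
Here $C$ is a constant, $a$ and $w$ are smooth, $a(0)=0$, $a(1)=\pm2$ and
$w(0)=w(1)=0$.
\end{Lem}

\begin{proof}
The tangent $\bt$ is a $1$-periodic immersed curve in $S^2$ with geodesic
curvature $m$. Let $\psi$ be a diffeomorphism of $\RR$ with $\psi(\xi)=\xi$ for
$\xi\le0$ and $\psi(\xi)=\xi+2$ for $\xi\ge1$.

By Smale \cite{S}, two immersed arcs in a surface that agree near their ends are
regularly homotopic relative to the ends if their lifts to the unit tangent
bundle are homotopic relative to the ends. The lifts of $\bt$ and $\bt\circ\psi$
differ by the square of a loop, and $\pi_1(SO(3))=\ZZ/2$. Hence there is a
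smooth family of immersed curves $\bt_\lambda(\xi)$ in $S^2$, going from $\bt$
to $\bt\circ\psi$ and equal to $\bt$ outside a compact interval. Let $m_\lambda$
be their geodesic curvatures.

Choose a smooth function $k_\lambda(\xi)$ with
\[
 k_\lambda>|\partial_\xi m_\lambda|\,\max|c_2| ,
\]
such that $k_0=1$, $k_1=\psi'$, and $k_\lambda=1$ for large $|\xi|$. The
prescribed values satisfy the inequality because $\gamma$ is admissible, so a
partition of unity gives such a function. Define $r$ by $dr=k_\lambda\,d\xi$,
with $r=\xi$ near $-\infty$. Let $\gamma^\lambda(r)$ be the curve with tangent
$\bt_\lambda(\xi(r))$ that agrees with $\gamma$ near $-\infty$.

These curves are admissible by the choice of $k_\lambda$, and
$\gamma^0=\gamma^1=\gamma$. Near $+\infty$ we have $\xi=r+a(\lambda)$ with
$a(0)=0$ and $a(1)=-2$. There $\gamma^\lambda(r)$ is a translate of
$\gamma(r+a(\lambda))$, which gives \eqref{e:belt}. Since $U^0=U^1=U$ is
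periodic, $w(0)=w(1)=0$. For the other sign, run the family backwards and add
$2$ to $a$.
\end{proof}

\section{Isometric immersions of open surfaces in $\RR^4$}

In this section $(M,g)$ is a smooth connected noncompact Riemannian surface
without boundary.

\subsection{Overview of the construction}

There are three ingredients. The first fixes the position. Nash's $C^1$ theorem
replaces the given map by a nearby smooth map $f_0$ that shrinks all lengths by
nearly the same factor $s<1$. At small scales $f_0$ looks like $sI$.

The second inserts the missing metric. We add to $f_0$ a term of the form
$\rho\,U(\theta_1,\theta_2)$, written in a frame adapted to $f_0$. Here $\rho$
is a small positive function and $sI+U$ is a flat surface as in
Section~\ref{s:flat}. The differentials of the phases $\theta_i$ must be almost
orthonormal for the complete metric $\rho^{-2}g$. If such phases existed
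everywhere, then $d\theta_1^2+d\theta_2^2$ would be a complete flat metric, and
most surfaces have none. We therefore let the phases wind around a sparse set of
points. Lemma~\ref{l:belt} fills in the surface near these dislocations.

The third removes the remaining error. At scale $\rho$ the surface is everywhere
close to a member of one compact family of flat models. We show that the
linearized equation is then uniformly solvable, provided that no model carries a
stress in equilibrium. The product $\Phi[c]$ does carry one, so it must first be
twisted.

\subsection{Some notation}

Products of $1$-forms are symmetric, and a dot also includes the inner product
of $\RR^4$. Given a metric $h$, we write $K$ for its curvature,
$\Delta=\operatorname{tr}\nabla^2$, and
$(D\eta)_{ij}=\frac12(\nabla_i\eta_j+\nabla_j\eta_i)$. The norm $\|\cdot\|_k$ is
the supremum of the $C^{k,1/2}$ norms on unit balls, and $\mathcal C^k$ is the
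corresponding Banach space.

\subsection{The Nash step}

We use the following form of Nash's theorem \cite{N}; see also
\cite[\S2.4.9]{G1}. Given a strictly short smooth immersion of a Riemannian
surface into $\RR^4$ and a positive continuous function $\epsilon$, there is an
isometric $C^1$ immersion that is pointwise within $\epsilon$ of it.

\begin{Lem}[Position]\label{l:position}
Let $f:M\to\RR^4$ have Lipschitz constant less than $s$. Let $\delta>0$, and let
$\epsilon$ be a positive continuous function. There are a smooth map $f_0$ and
an orthogonal bundle isomorphism $(A,B):TM\oplus TM\to M\times\RR^4$ with
\[
 |f_0-f|<\epsilon,\qquad |df_0-sA|<\delta .
\]
\end{Lem}

\begin{proof}
By mollification and a partition of unity, we may assume that $f$ is smooth and
strictly short for $s^2g$. Immersions of surfaces into $\RR^4$ are dense in the
Whitney $C^1$ topology, so we may also assume that $f$ is an immersion. Apply
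Nash's theorem to $s^2g$ and smooth the result in the Whitney $C^1$ topology.
This gives $f_0$, and $A$ is the isometric factor in the polar decomposition of
$df_0$.

Since $M$ is homotopy equivalent to a graph, plane bundles over $M$ are
classified by $w_1$. The normal bundle of $f_0$ has the same $w_1$ as $TM$, so
there is a bundle isometry $B$ from $TM$ onto it.
\end{proof}

\subsection{The linearized equation}\label{ss:linear}

Let $\alpha$ be an $\RR^4$-valued $1$-form on a connected surface with metric
$h$. Call $\alpha$ \emph{regular} if at each point the following hold:
\begin{enumerate}
\item[(R1)] $\alpha$ is injective.
\item[(R2)] The component of $D\alpha$ normal to the image of $\alpha$, as a
linear map from symmetric contravariant $2$-tensors to the normal plane, is
onto. Its kernel is spanned by a nondegenerate tensor $Q$.
\end{enumerate}
We normalize $|Q|=1$ and define a vector field $V$ by $Q(D\alpha)=\alpha(V)$.
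The pair $(Q,V)$ is determined up to sign. The scalar $\varphi$ below is
therefore a section of a flat real line bundle, which does not affect any of the
arguments.

By (R1) and (R2), the pointwise map $Y\mapsto(\alpha\cdot Y,D\alpha\cdot Y)$ is
injective on $\RR^4$. By counting dimensions, its image consists of the pairs
$(T,W)$ with $Q(W)=T(V)$. Given a $1$-form $N$ and a symmetric tensor $S$, we
want to solve
\begin{equation}\label{e:lin}
 \alpha\cdot dY=DN+S .
\end{equation}
Since $\alpha\cdot dY=D(\alpha\cdot Y)-D\alpha\cdot Y$, it suffices to have
\begin{equation}\label{e:alg}
 \alpha\cdot Y=N+\eta,\qquad D\alpha\cdot Y=D\eta-S
\end{equation}
for some $1$-form $\eta$. Put $P\eta=Q(D\eta)-\eta(V)$. The system \eqref{e:alg}
has a solution, necessarily unique, exactly when $P\eta=Q(S)+N(V)$. Reductions
of this kind to an underdetermined operator appear in \cite[\S2.3.8]{G1}. We
take $\eta=P^*\varphi$, where
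\begin{equation}\label{e:PP}
 PP^*\varphi=Q(S)+N(V),\qquad
 P^*\varphi=-\operatorname{div}(\varphi Q)-\varphi V .
\end{equation}
The operator $PP^*$ is elliptic, with symbol $|Q\xi|^2$. If $N,S\in\mathcal C^2$
and $\varphi\in\mathcal C^4$, then $Y\in\mathcal C^2$.

Since $Q$ is nondegenerate, we can write
$P^*\varphi=-Q(d\varphi-\varphi\,\omega)$ for a $1$-form $\omega$. Call $\alpha$
\emph{unstressed} if $d\omega\not\equiv0$. In that case
\begin{equation}\label{e:nokernel}
 P^*\varphi=0\quad\text{implies}\quad\varphi=0 .
\end{equation}
Indeed, $d\varphi=\varphi\,\omega$ gives $\varphi\,d\omega=0$, and a solution
that vanishes at one point vanishes everywhere. We call a map $\Phi$ regular or
unstressed if $d\Phi$ is.

By \eqref{e:II}, every $\Phi=\Phi[\gamma]$ is regular, with $Q$ proportional to
the symmetric product of $\partial_r$ and $\partial_y$ in the coordinates
$(r,y)$. To find $d\omega$, note that
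$\alpha(P^*\varphi)=-\nabla_i(\varphi Q^{ij}\alpha_j)$. After multiplying
$\varphi$ by a fixed nowhere vanishing function, this is a nonzero multiple of
\[
 (\varphi\Phi_y)_r+(\varphi\Phi_r)_y
 =\varphi_r\Phi_y+
 \bigl(\varphi_y+2\varphi\,\partial_y\log(1+c_2m')\bigr)\Phi_r .
\]
The multiplication changes $\omega$ by an exact form. Therefore
\begin{equation}\label{e:domega}
 d\omega=-\frac{2\,c_2'(y)\,m''(r)}{(1+c_2(y)\,m'(r))^2}\;dr\wedge dy .
\end{equation}

\subsection{A uniform correction lemma}

A \emph{model family} is a set $\cF$ of smooth, regular, unstressed isometric
immersions $\RR^2\to\RR^4$ whose differentials form a translation invariant
compact subset of $C^\infty_{\rm loc}$.

\begin{Lem}[Uniform correction]\label{l:correct}
For each model family $\cF$ there is $\delta>0$ with the following property.
Let $h$ be a metric, $\sigma$ a $1$-form and $\alpha$ an $\RR^4$-valued $1$-form
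on $M$, all smooth. Suppose that each point is the center of a chart onto the
disk of radius $1/\delta$ in which
\[
 (h,\sigma,\alpha)\ \text{ is within $\delta$ in $C^8$ of }\
 (dx^2+dy^2,\,0,\,d\Phi)
\]
for some $\Phi\in\cF$. Then there is a smooth $Y:M\to\RR^4$ with $\|Y\|_2\le1$
and
\begin{equation}\label{e:exact}
 (\alpha+dY+Y\sigma)\cdot(\alpha+dY+Y\sigma)=h .
\end{equation}
\end{Lem}

\begin{proof}
All constants in this proof depend only on $\cF$. For small $\delta$, the metric
$h$ is complete, $\alpha$ is regular, and $PP^*$ is uniformly elliptic with
coefficients bounded in $\mathcal C^2$.

We first {\bf invert} $PP^*:\mathcal C^4\to\mathcal C^2$. Choose $\mu_0>0$ so
that the zeroth order coefficient of $PP^*+\mu_0$ is at least $1$. We claim that
for small $\delta$
\begin{equation}\label{e:apriori}
 \|\varphi\|_4\le C\,\|(PP^*+\mu)\varphi\|_2
 \qquad\text{for all }\varphi\in\mathcal C^4,\ \mu\in[0,\mu_0].
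\end{equation}
By the Schauder estimates it is enough to bound $\sup|\varphi|$. If this fails,
there are data with $\delta_n\to0$, $\sup|\varphi_n|=1$ and
$\|(PP^*+\mu_n)\varphi_n\|_2\to0$. Pass to a limit in charts centered at points
where $|\varphi_n|>1/2$. We obtain $\Phi\in\cF$, $\mu\ge0$, and a bounded
nonzero solution of $(PP^*+\mu)\varphi=0$ on $\RR^2$, where $P$ is now the
operator of $d\Phi$. For compactly supported $\chi$, integration against
$\chi^2\varphi$ gives
\[
 \int|P^*(\chi\varphi)|^2+\mu\int\chi^2\varphi^2
 =\int\varphi^2\,|Q\,d\chi|^2\le\int|d\chi|^2 .
\]
Logarithmic cutoffs equal to $1$ on any given disk make the right side
arbitrarily small. Hence $P^*\varphi=0$, contradicting \eqref{e:nokernel}. This
proves \eqref{e:apriori}.

The operator $PP^*+\mu_0$ is onto, as one sees by solving Dirichlet problems on
an exhaustion and using the maximum principle. By \eqref{e:apriori} and the
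method of continuity, $PP^*$ is invertible. Thus \eqref{e:alg} and \eqref{e:PP}
define a linear solution operator $Y=\mathcal R(N,S)$ for \eqref{e:lin}, with
\[
 \|\mathcal R(N,S)\|_2\le C\,(\|N\|_2+\|S\|_2).
\]

We next solve the {\bf nonlinear equation}, using G\"unther's device \cite{Gu}
to avoid a loss of derivatives. On tensors,
$\Delta-1:\mathcal C^2\to\mathcal C^0$ has a bounded inverse. This follows from
the maximum principle for the squared norm (in the Omori--Yau form for
uniqueness) and the Schauder estimates. For $Y\in\mathcal C^2$ define
$N_0,S_0\in\mathcal C^2$ by
\begin{equation}\label{e:gunther}
\begin{aligned}
 (\Delta-1)N_0&=2\,\Delta Y\cdot dY,\\
 (\Delta-1)S_0&=2\,\nabla^kdY\cdot\nabla_kdY-2\,\Delta Y\cdot\nabla^2Y\\
 &\qquad+(2K-1)\,dY\cdot dY-[\Delta,D]N_0 .
\end{aligned}
\end{equation}
The commutator has order one, with coefficients given by $K$ and $dK$. From
$\Delta\,dY=d\Delta Y+K\,dY$ we see that $\Delta-1$ annihilates
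$dY\cdot dY-DN_0-S_0$ in the sense of distributions. This tensor is bounded, so
\[
 dY\cdot dY=DN_0+S_0 .
\]
We also have $\sigma\cdot d|Y|^2=D(|Y|^2\sigma)-|Y|^2D\sigma$. Hence
\eqref{e:exact} is the equation \eqref{e:lin} with
\begin{align*}
 2N&=-N_0-|Y|^2\sigma,\\
 2S&=h-\alpha\cdot\alpha-S_0-2(\alpha\cdot Y)\,\sigma+|Y|^2(D\sigma-\sigma^2).
\end{align*}
On the ball $\|Y\|_2\le b\le1$, the map $Y\mapsto\mathcal R(N,S)$ has norm at
most $C(\delta+b^2)$ and Lipschitz constant at most $C(\delta+b)$. For
$b=2C\delta$ and small $\delta$ it is a contraction of this ball. Its fixed
point solves \eqref{e:exact}.

Finally, we prove that $Y$ is {\bf smooth}. The terms of $N$ and $S$ that
contain $Y$ explicitly have coefficients of size $O(\delta)$. So \eqref{e:alg}
and the pointwise implicit function theorem express $Y$ as a smooth function of
the point, of $N_0$ and $S_0$, and of the $2$-jet of $\varphi$. Substituting
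this in \eqref{e:gunther} and \eqref{e:PP} gives a smooth nonlinear system for
$(N_0,S_0,\varphi)\in\mathcal C^2\times\mathcal C^2\times\mathcal C^4$.

Give the unknowns the Douglis--Nirenberg weights $(2,2,4)$ and the equations the
weights $(0,0,-2)$. For $|\xi|=1$, the principal symbol of the linearization is
within $O(\delta)$ of a bounded block triangular matrix with diagonal blocks
$-1$, $-1$ and $|Q\xi|^2$. The system is therefore elliptic. A solution of a
smooth nonlinear elliptic system is smooth if each unknown has H\"older
continuous derivatives up to its weight \cite[\S11]{ADN}. Hence $Y$ is smooth.
\end{proof}

\subsection{A family of unstressed models}

By \eqref{e:domega}, twisting the ribbon removes the stress. However,
Lemma~\ref{l:belt} inserts periods only in the direction of the ribbon, and we
need both directions. So we must pass from a twist in $x$ to a twist in $y$
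through unstressed flat surfaces.

\begin{Lem}[Exchanging the twist]\label{l:path}
There is a smooth family $\Phi_t=sI+U_t$, $t\in[0,1]$, of regular unstressed
isometric immersions of $\RR^2$ such that:
\begin{enumerate}
\item $U_t$ is $\ZZ^2$-periodic and $U_{1-t}(y,x)=JU_t(x,y)$.
\item $\Phi_1=\Phi[\gamma]$ for an admissible $\gamma$ with
$\gamma(r+1)=\gamma(r)+sE_1$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $v\not\equiv0$ be smooth, even, $1$-periodic and zero on some interval. For
small $t$, let $\gamma_t$ be the curve
\[
 c_1E_1+\nu(t)\,c_2E_2+t\,vE_4 ,
\]
parametrized by arclength from $0$. Here $\nu(t)=1+O(t^2)$ is chosen, by the
implicit function theorem, so that one period has length $1$. These curves are
admissible, and $\gamma_0=c$.

Let $\dot m$ be the $t$-derivative of $m$ at $t=0$. It is obtained from $v$ by a
linear differential operator of order three with nowhere vanishing leading
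coefficient. Thus $\dot m$ vanishes on an interval, and $\dot m\not\equiv0$ by
uniqueness for ordinary differential equations. The same two properties follow
for $\dot m''$. The zeros of $c_2'$ are isolated, so $\dot m''$ and $c_2'$ are
linearly independent.

For small $t_1,t_2$ put
\[
 \Psi_{t_1,t_2}(x,y)=\Phi[\gamma_{t_1}](x,y)+J\,\Phi[\gamma_{t_2}](y,x)
 -\Phi[c](x,y).
\]
This differs from $sI$ by a periodic map, and it is isometric when $t_1t_2=0$.
Since $v$ is even, it intertwines $x\mapsto-x$ with the reflection
$E_1\mapsto-E_1$, and $y\mapsto-y$ with the reflection $E_3\mapsto-E_3$.

We run the contraction from the proof of Lemma~\ref{l:correct} on the flat torus
$\RR^2/\ZZ^2$, with $\sigma=0$ and $\alpha=d\Psi_{t_1,t_2}$, among maps $Y$ with
these two symmetries. Only the inversion of $PP^*$ needs a new argument. At
$t_1=t_2=0$ we have
\[
 Q=\tfrac1{\sqrt2}(\partial_x\otimes\partial_y+\partial_y\otimes\partial_x),
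 \qquad V=0,\qquad PP^*=-\tfrac12\Delta .
\]
By continuity, each reflection changes the sign of $(Q,V)$ for all small
$t_1,t_2$. For invariant $N$ and $S$, the right side of \eqref{e:PP} is
therefore odd in both $x$ and $y$. On such functions $PP^*$ is invertible at
$t_1=t_2=0$, and hence nearby. The resulting $\eta$ is invariant, so $Y$ has the
required symmetries.

We obtain regular isometric immersions
$\Phi_{t_1,t_2}=\Psi_{t_1,t_2}+Y_{t_1,t_2}$. The fixed point depends smoothly on
the parameters in $\mathcal C^2$. Differentiating the elliptic system in the
parameters shows that it is smooth in all variables. By uniqueness of the small
fixed point, $Y_{t_1,t_2}=0$ when $t_1t_2=0$, and
\[
 \Phi_{t_2,t_1}(y,x)=J\,\Phi_{t_1,t_2}(x,y).
\]
Formula \eqref{e:domega} thus applies along both parameter axes, and gives
\[
 d\omega=2\bigl(t_2\,c_2'(x)\,\dot m''(y)-t_1\,\dot m''(x)\,c_2'(y)\bigr)\,
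 dx\wedge dy+O(t_1^2+t_2^2).
\]
The two products are linearly independent. Hence $\Phi_{t_1,t_2}$ is unstressed
for all small $(t_1,t_2)\ne0$. Fix a small $t_*>0$ and take
$\Phi_t=\Phi_{t\,t_*,\,(1-t)t_*}$.
\end{proof}

Apply Lemma~\ref{l:belt}, with both signs, to the curve $\gamma$ in (2). Let
$\cF$ consist of the maps $\Phi_t$ and $\Phi[\gamma^\lambda]$, and of all maps
obtained from them by translating or exchanging the variables and applying
$O(4)$. Each $\Phi[\gamma^\lambda]$ is regular. It is unstressed because it
agrees with the periodic model $\Phi_1$ on a half-plane. It is periodic in $y$
up to translation, and by \eqref{e:belt} the limits of its differential as
$x\to\pm\infty$ are translates of $d\Phi_1$. Thus $\cF$ is a model family. It
depends only on $s$.

\subsection{Choice of scales and parameters}\label{ss:scales}

Let $\delta$ be given by Lemma~\ref{l:correct} for this family. Suppose that
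$f_0:M\to\RR^4$ is smooth and that $(A,B):TM\oplus TM\to M\times\RR^4$ is an
orthogonal isomorphism with
\begin{equation}\label{e:position}
 |df_0-sA|<\delta/4 .
\end{equation}

Let $\tM$ be the orientation double cover, with involution $\iota$. If $M$ is
orientable, this is two copies of $M$. As $M$ is noncompact, it has a unit
vector field. Rotating its lift by $\mp\pi/4$ gives an orthonormal frame
$X_1,X_2$ on $\tM$ whose members are exchanged by $\iota$. Then
\[
 G=(AX_1,BX_1,AX_2,BX_2):\tM\longrightarrow O(4)
 \qquad\text{satisfies}\qquad G\circ\iota=GJ .
\]

Let $R$ be large. For a smooth positive function $\rho$ on $M$ put
\[
 h=\rho^{-2}g,\qquad \sigma=d\log\rho ,
\]
and let $e^1,e^2$ be the coframe dual to $\rho X_1,\rho X_2$. The \emph{chart at}
$p\in\tM$ is
\[
 (x,y)\longmapsto\exp^g_p\bigl(\rho(p)(xX_1+yX_2)\bigr),\qquad
 x^2+y^2<(100R)^2 .
\]
We choose $\rho$ so that the following holds.
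\begin{enumerate}
\item[(S)] Each chart is defined and projects to an embedding in $M$. In it,
$h$, $\sigma$, $e^1$, $e^2$, $G$ and $df_0(X_i)$ are within $R^{-20}$ in
$C^{12}$ of $dx^2+dy^2$, $0$, $dx$, $dy$, $G(p)$ and $df_0(X_i)(p)$,
respectively.
\end{enumerate}
Each differentiation in the chart brings a factor $\rho(p)$. So (S) holds as
soon as $\rho$ and its first $13$ covariant derivatives for $g$ are bounded by a
small enough positive continuous function. Such a $\rho$ is obtained by summing
a locally finite family of bump functions with small positive coefficients. It
can be taken smaller than any prescribed positive continuous function.

From now on distances are measured with $h$. Call a function \emph{slow} if, in
the charts, its derivatives of order $k$ are bounded by $CR^{-k}$ for
$1\le k\le10$, where $C$ depends only on $s$. By (S), if $(x,y)$ and $(x',y')$
are overlapping charts, then $x-x'$ and $y-y'$ are slow.

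\subsection{The phases}

The proof of the next lemma is an elementary case of Donaldson's method for
obtaining uniform transversality \cite{D}.

\begin{Lem}[Phases with sparse dislocations]\label{l:phase}
There is an absolute constant $r_0\in(0,1)$ such that, for large $R$ and
$\ell=r_0R$, there is a smooth $\zeta:\tM\to\CC$ with these properties:
\begin{enumerate}
\item The zeros of $\zeta$ are nondegenerate. The zeros of $\zeta$ and of
$\zeta\circ\iota$ are all distinct and at least $20\ell$ apart.
\item Put $\theta_1=\pi^{-1}\arg\zeta\in\RR/2\ZZ$. In every chart, $\theta_1-x$
is slow at distance at least $\ell/2$ from the zeros of $\zeta$.
\end{enumerate}
\end{Lem}

\begin{proof}
For complex functions $z_1,z_2$ on the closed disk of radius $3$, let
$\Lambda(z_1,z_2)$ be the minimum over the closed disk of radius $2$ of
\[
 \min\bigl\{\,|z_1|+|\det dz_1|,\ \ |z_2|+|\det dz_2|,\ \ |z_1|+|z_2|\,\bigr\}.
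\]
By Sard's theorem, for any $C^1$ pair there are arbitrarily small $a_1,a_2\in\CC$
with $\Lambda(z_1+a_1,z_2+a_2)>0$. Since $\Lambda$ is continuous in $C^1$, the
Arzel\`a--Ascoli theorem makes this uniform:
\begin{enumerate}
\item[($*$)] Given $C,b>0$, there is $b'>0$ such that, if $\|z_i\|_{C^2}\le C$,
then $\Lambda(z_1+a_1,z_2+a_2)\ge b'$ for some $a_i$ with $|a_i|<b$.
\end{enumerate}

Take a maximal $R$-separated subset of $M$. Let $p_j$ be its lifts to $\tM$,
with charts $(x_j,y_j)$. The coordinate disks of radius $2R$ cover $\tM$. Color
the points in $M$ with an absolutely bounded number of colors, so that the disks
of radius $5R$ of any one color are disjoint. Let $\chi_j$ be a slow cutoff,
equal to $1$ on the disk of radius $3R$ and supported in the disk of radius
$4R$. We take
\[
 \zeta=\sum_j a_j\,\chi_j\,e^{i\pi x_j},\qquad |a_j|\le1 .
\]
In the $j$-th chart consider the pair
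\[
 z_1=\zeta\,e^{-i\pi x_j},\qquad z_2=(\zeta\circ\iota)\,e^{-i\pi y_j}.
\]
Both functions are bounded and slow. As functions of $(x_j/R,y_j/R)$ they are
therefore uniformly bounded in $C^2$. Let $\Lambda_j$ be the value of $\Lambda$
on this pair. The chart at $p_{j'}=\iota(p_j)$ is the chart at $p_j$ with the
coordinates exchanged. So $\Lambda_{j'}=\Lambda_j$, and on the disk of radius
$3R$ the coefficients $a_j$ and $a_{j'}$ enter $z_1$ and $z_2$ as additive
constants.

Start with all coefficients zero and choose them one color at a time, using
($*$). Choices of the same color do not interact. At each stage take $b$ so
small that the lower bounds already obtained drop by at most one half. After the
last color, every $\Lambda_j$ is bounded below by an absolute positive constant.

Where $|z_i|$ is small, $|\det dz_i|$ is now bounded below. By the inverse
function theorem, $z_i$ is then injective on a disk of definite size in the
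rescaled coordinates, and has a zero within distance $C|z_i|$. Together with the
lower bound for $|z_1|+|z_2|$, this gives (1) for small $r_0$. It also bounds
$|z_1|$ below at distance at least $\ell/2$ from the zeros of $\zeta$. Since
$\theta_1-x_j=\pi^{-1}\arg z_1$, this gives (2).
\end{proof}

\subsection{The approximate immersion}

We first put $\theta_1$ in a standard form near each zero $q$ of $\zeta$. In the
chart at $q$, let $W_k$ be the square $\max(|x|,|y|)\le k\ell$. The squares
$W_6$ and their images under $\iota$ are pairwise disjoint.

Let $\lambda(y)\in[0,1]$ be a slow function, equal to $0$ for $y\le-\ell$ and to
$1$ for $y\ge\ell$. With $a$ from Lemma~\ref{l:belt}, define on
$W_5\setminus W_1$
\[
 \theta_*=0\quad\text{for }x\le0,\qquad
 \theta_*=a(\lambda(y))\quad\text{for }x\ge0 .
\]
This is a smooth slow map to $\RR/2\ZZ$, and its degree around $q$ is $a(1)/2$.
The map $\theta_1-x$ has degree $\pm1$. Choose the sign in Lemma~\ref{l:belt} so
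that the degrees agree. Then $\theta_1-x-\theta_*$ lifts to a bounded slow real
function. Subtracting from $\theta_1$ its product with a slow cutoff, we arrange
that
\begin{equation}\label{e:standard}
 \theta_1=x+\theta_*\qquad\text{on }W_3\setminus W_1 ,
\end{equation}
without changing $\theta_1$ outside $W_4$. Do this at every zero, and then put
$\theta_2=\theta_1\circ\iota$. In every chart, $\theta_1-x$ is slow outside the
squares $W_1$, and $\theta_2-y$ is slow outside the squares $\iota W_1$.

Choose a slow function $t:\tM\to[0,1]$ with $t\circ\iota=1-t$, equal to $1$ on
each $W_5$ and to $1/2$ outside the squares $W_6$ and $\iota W_6$. Outside the
squares $W_1$ and $\iota W_1$ define
\begin{equation}\label{e:outer}
 u=U_t(\theta_1,\theta_2).
\end{equation}
Lemma~\ref{l:path} gives $u\circ\iota=Ju$. On each $W_3$ define
\begin{equation}\label{e:inner}
 u=U^{\lambda(y)}(x,\theta_2)-\chi(x)\,w(\lambda(y)),
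\end{equation}
where $\chi$ is slow, equal to $0$ for $x\le0$ and to $1$ for $x\ge\ell$.

For large $R$ the two formulas agree on $W_3\setminus W_1$, by \eqref{e:belt}
and \eqref{e:standard}. Indeed, both equal $U_1(x,\theta_2)$ where $|y|>\ell$ or
$x<-\ell$, and both equal $U_1(x+a(\lambda(y)),\theta_2)$ where $x>\ell$. Extend
$u$ over $\iota W_3$ by the rule $u\circ\iota=Ju$. The result is a smooth map
$u:\tM\to\RR^4$, bounded by a constant that depends only on $s$. Since $Gu$ is
invariant under $\iota$, the map
\[
 F_0=f_0+\rho\,Gu
\]
is defined on $M$.

\begin{Lem}[Controlled metric inflation]\label{l:inflate}
Assume \eqref{e:position}. Let $R$ be large enough, depending only on $s$, and
let $\rho$ satisfy (S). Then there is a smooth isometric immersion
$F:(M,g)\to\RR^4$ with
\[
 |F-f_0|\le C\rho,\qquad |\mathrm{II}_F|\le C/\rho ,
\]
where $C$ depends only on $s$.
\end{Lem}

\begin{proof}
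We check the hypothesis of Lemma~\ref{l:correct} for
\[
 \alpha=\rho^{-1}dF_0=df_0(X_1)\,e^1+df_0(X_2)\,e^2+G\,du+(dG+\sigma G)\,u .
\]
Fix $p\in\tM$ and work on the disk of radius $1/\delta$ in its chart. The
domains of \eqref{e:outer} and \eqref{e:inner} overlap in a band of width
$2\ell$. So for large $R$, after replacing $p$ by $\iota(p)$ if necessary, one
of these formulas holds on the whole disk.

The two phases in that formula differ from the coordinates of the chart by slow
functions, and $t$, $\lambda$ and $\chi w$ are slow. On our disk a slow function
is within $O(1/R)$ of a constant in $C^{10}$. Hence $du$ is within $O(1/R)$ in
$C^8$ of $dU$, where $U$ is a translate of one of the maps $U_t$ or $U^\lambda$.

By (S) and \eqref{e:position}, the first two terms of $\alpha$ together are
within $\delta/2+O(1/R)$ of $G(p)\,s\,dI$. By (S), the last term is $O(1/R)$.
Thus, for large $R$, the form $\alpha$ is within $\delta$ in $C^8$ of the
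differential of $G(p)(sI+U)$. This is the differential of a member of $\cF$. The
conditions on $h$ and $\sigma$ are part of (S).

Let $Y$ be given by Lemma~\ref{l:correct} and put $F=F_0+\rho Y$. Then
\[
 dF=\rho\,(\alpha+dY+Y\sigma),
\]
so $dF\cdot dF=\rho^2h=g$ by \eqref{e:exact}. The first estimate holds because
$u$ and $Y$ are bounded. In the chart at $p$, the map $F/\rho(p)$ has
orthonormal first derivatives and bounded second derivatives at the origin. This
gives the second estimate.
\end{proof}

\subsection{Approximation and bounded curvature}

We can now prove the two results described in the introduction.

\begin{Thm}\label{t:main}
Let $(M,g)$ be a smooth connected noncompact Riemannian surface without
boundary. Let $f:M\to\RR^4$ have Lipschitz constant less than $1$, and let
$\epsilon:M\to(0,\infty)$ be continuous. Then there is a $C^\infty$ isometric
immersion $F:M\to\RR^4$ with
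\[
 |F-f|<\epsilon\qquad\text{on }M .
\]
\end{Thm}

\begin{proof}
Choose $s<1$ larger than the Lipschitz constant of $f$. This fixes $\cF$,
$\delta$, $R$ and the constant $C$ of Lemma~\ref{l:inflate}.
Lemma~\ref{l:position} gives $f_0$, $A$ and $B$ that satisfy \eqref{e:position}
and $|f_0-f|<\epsilon/2$. Choose $\rho$ satisfying (S) and $C\rho<\epsilon/2$,
and apply Lemma~\ref{l:inflate}.
\end{proof}

\begin{Cor}
For $M$ as above, a map $M\to\RR^4$ is a locally uniform limit of smooth
isometric immersions if and only if it is $1$-Lipschitz. If $M$ is complete,
then it has a proper smooth isometric immersion into $\RR^4$.
\end{Cor}

\begin{proof}
Limits of isometric immersions are $1$-Lipschitz. Conversely, if $f$ is
$1$-Lipschitz, apply Theorem~\ref{t:main} to $(1-1/n)f$ with $\epsilon=1/n$. For
the last claim, apply it to $\frac12\operatorname{dist}(o,\cdot)\,E_1$, where
$o\in M$, with $\epsilon=1$.
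\end{proof}

\begin{Thm}\label{t:hyp}
There is a proper $C^\infty$ isometric immersion $\HH^2\to\RR^4$ with bounded
second fundamental form. There is also a $C^\infty$ isometric immersion with
bounded second fundamental form whose image lies in any prescribed open ball.
\end{Thm}

\begin{proof}
Take $s=0$. Identify $\HH^2$ with the group of orientation preserving affine
maps of the line, and use a left invariant unit vector field in
Subsection~\ref{ss:scales}. Choose $A$ and $B$ so that $G$ is the identity on
one sheet of $\tM$.

The function $b=\log\cosh\operatorname{dist}(o,\cdot)$ is smooth and proper,
with $|db|<1$ and $\nabla^2b=g-db^2$. All of its covariant derivatives of
positive order are therefore bounded. Let $f_0=(\delta/8)\,b\,E_1$, or let $f_0$
be the constant map to the center of the ball. In both cases \eqref{e:position}
holds. By homogeneity and the bounds on $b$, condition (S) holds for every
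sufficiently small \emph{constant} $\rho$. Lemma~\ref{l:inflate} now gives both
statements.
\end{proof}

\section{Final comments and further questions}

By Hilbert's theorem, $\RR^4$ cannot be replaced by $\RR^3$ in either result.
Theorem~\ref{t:main} and the theorem of \cite{O} together show that every smooth
Riemannian surface without boundary has a smooth isometric immersion into
$\RR^4$. Our proofs do not use \cite{O}.

Three questions are left open by the argument.

\begin{Que}
Does Theorem~\ref{t:main} hold for every closed surface?
\end{Que}

We used noncompactness to find a unit vector field and to identify the normal
bundle of $f_0$ with $TM$. When the Euler characteristic is nonzero, additional
models would be needed at the zeros of a vector field.

\begin{Que}
Can a short embedding of an open surface into $\RR^4$ be approximated by smooth
isometric embeddings?
\end{Que}

The curve $c$ has loops, and we make no attempt to separate the resulting
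sheets.

\begin{Que}
Does Theorem~\ref{t:main} hold for a strictly short map whose differential has
norm tending to one at infinity?
\end{Que}

The model family degenerates as $s\to1$, so this would require a version of
Lemma~\ref{l:correct} with constants that vary over the surface.

\end{document}
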